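\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\p}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Int}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\title[Brownian Motions off a Compact Set]{Brownian Motions off a Compact Set\\ and Analytic Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Brownian motion off a compact set $K\subset\C$ is a continuous process which moves as a planar Brownian motion while it is outside~$K$. It is shown that all such processes are delayed Brownian motions if and only if the analytic capacity $\gamma(K)$ vanishes. Thus the uniqueness question in Feller's boundary problem is equivalent to Painlev\'e's problem. In general, the largest possible mean displacement at time $t$ is $(\gamma(K)+o(1))\log t$. For a large class of Cantor sets, the reflecting Brownian motions are characterized by bounded holomorphic functions on the complement.
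\end{abstract}

\maketitle

\section{Introduction}

Feller~\cite{Fe52} asked for all Markov processes on a half line which behave as a Brownian motion away from the origin. By his work and that of It\^o and McKean~\cite{IM63}, a particle with continuous paths has three options at the origin: it can be killed, delayed or reflected. Kostrykin, Potthoff and Schrader~\cite{KPS12} proved that the same three mechanisms exhaust the possibilities at the vertices of a finite metric graph (see also~\cite{FW93}, and~\cite{We18} for processes with jumps). They correspond to the three terms of the Wentzell condition
\begin{equation}\label{graph}
 a_v u(v)-\sum_{l} b_{v_l}u'(v_l)+\frac12\,c_v u''(v)=0 .
\end{equation}
Killing and delay only affect the clock. The weights $b_{v_l}$ are the part of the data which changes the route of the particle.

In the plane a Brownian path does not hit a given point. Feller's problem therefore begins with a question which does not arise on a graph: \emph{which sets can carry a boundary condition at all?} For killing and delay the answer is classical. The set has to be hit, and by Kakutani's theorem~\cite{Ka44} this means that its logarithmic capacity is positive. For reflection there are sufficient conditions. Smooth curves carry the conditions of Wentzell~\cite{We59, SU65}. Motoo~\cite{Mo89} classified the periodic Feller extensions of Brownian motion in a half plane which have continuous paths and no sojourn on the boundary. Burdzy, Chen, Marshall and Ramanan~\cite{BCMR17} constructed oblique reflection in non-smooth simply connected domains. Bass and Chen~\cite{BC03} constructed Brownian motions whose drift is a measure of Kato class, and such measures exist on sets of Hausdorff dimension greater than one. To our knowledge no necessary and sufficient condition was known.

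We answer the question for every compact set $K\subset\C$, without any Markov or semimartingale assumption on the process. Reflection on $K$ is possible precisely when the \emph{analytic capacity} $\gamma(K)$ is positive. Ahlfors~\cite{Ah47} introduced this quantity for the study of Painlev\'e's problem, which asks for the removable singularities of bounded holomorphic functions. That problem was solved by David~\cite{Da98} for sets of finite length, and by Tolsa~\cite{To03} in general. Their theorems now give geometric criteria for uniqueness in Feller's problem. We also prove the formula
\begin{equation}\label{formula}
 \gamma(K)=\lim_{t\to\infty}\frac{1}{\log t}\,\sup_X\,\bigl|E(X_t)-X_0\bigr|,
\end{equation}
in which $X$ ranges over the Brownian motions off $K$ with a fixed starting point outside~$K$. So analytic capacity measures how far a set can push a Brownian particle, much as Newtonian capacity measures the rate at which a set absorbs such particles~\cite{Sp64}.

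Two ideas in the proofs have earlier sources. For a disc or a half plane, the description of a reflection by the invariant density and its harmonic conjugate goes back to~\cite{Mo89, BCMR17}. The representation of a Brownian occupation density as a difference of two potentials is standard in the theory of Skorokhod embedding, e.g.~\cite{BC74}. The new point is that for an arbitrary set, continuity of the paths forces the error in this representation to be the real part of a single valued holomorphic function, while positivity of occupation times bounds it from one side.

Section~\ref{s:main} contains the definitions and the three main theorems. In section~\ref{s:occ} we analyse occupation measures, and in section~\ref{s:con} we construct diffusions from bounded holomorphic functions. Theorems~\ref{thm1} and~\ref{thm2} are proved in section~\ref{s:p12}, and theorem~\ref{thm3}, which concerns classification, in section~\ref{s:p3}. Section~\ref{s:dim} explains why the results are special to the plane. Two appendices collect known facts about divergence form operators and about a class of null sets.

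Some questions remain. We do not classify all Brownian motions off an arbitrary set of positive capacity, and in theorem~\ref{thm3} we do not determine which functions of norm one occur. It would also be interesting to derive Tolsa's semiadditivity of $\gamma$ from~\eqref{formula}.

\section{Main Results}\label{s:main}

Throughout, $K\subset\C$ is compact and non-empty, $\Omega=\C\setminus K$, and $dA$ denotes area. Let $\cB(K)$ be the set of holomorphic functions $f$ on $\Omega$ with $|f|\le1$ and $f(\infty)=0$. Let $\cB^\circ(K)$ consist of those with $\sup|f|<1$. With $f'(\infty)=\lim_{z\to\infty}zf(z)$, the analytic capacity is
\[
 \gamma(K)=\sup\bigl\{|f'(\infty)|,\ f\in\cB(K)\bigr\}.
\]
If $\gamma(K)=0$, then $K$ is totally disconnected and has area zero, $\Omega$ is connected, and $\cB(K)=\{0\}$; see~\cite[Chapter~1]{To14}.

\begin{definition}\label{def1}
A \emph{Brownian motion off $K$} is a continuous adapted process $(X_t,\,t\ge0)$ in $\C$, with a deterministic starting point, such that
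\begin{equation}\label{mart}
 \chi(X_t)-\frac12\int_0^t\Delta\chi(X_s)\,ds
\end{equation}
is a martingale for every $\chi\in C_c^\infty(\Omega)$. It is a \emph{delayed Brownian motion} if it is a martingale and its real and imaginary parts satisfy
\[
 \langle X^j,X^k\rangle_t=\delta_{jk}I_t,\qquad I_t=\int_0^t1_\Omega(X_s)\,ds .
\]
\end{definition}

\begin{remarks}
The condition says that after any stopping time at which $X$ is in $\Omega$, it moves as a planar Brownian motion until it hits $K$. On $K$ nothing is required except continuity. A delayed Brownian motion has the form $X_t=W(I_t)$, where $W$ is a planar Brownian motion on a possibly enlarged probability space~\cite[Chapter~V]{RY99}. A process which is killed on $K$ is covered by the definition if we freeze it at its last position. By a \emph{diffusion} we mean a normal, Borel, strong Markov family $(P_z,\,z\in\C)$ of laws on continuous paths. We call it a Brownian motion off $K$ if it is one under each~$P_z$.
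\end{remarks}

Our first result identifies the sets which cannot reflect.

\begin{theorem}\label{thm1}
The following statements are equivalent.
\begin{enumerate}
\item[(a)] $\gamma(K)=0$.
\item[(b)] Every Brownian motion off $K$ is a delayed Brownian motion.
\item[(c)] Every Feller diffusion which is a Brownian motion off $K$ is a martingale.
\item[(d)] Suppose that $X=W+\ell$, where $W$ is a planar Brownian motion with respect to the filtration of $(X,W)$, and $\ell$ is a real, continuous, non-decreasing process with $\ell_0=0$ which grows only when $X\in K$. Then $\ell=0$.
\end{enumerate}
\end{theorem}

The equation in~(d) is a planar analogue of the equation of Harrison and Shepp~\cite{HS81} for skew Brownian motion. Thus if $K$ can deflect the particle in any way, it can also do so by pushing it in one fixed direction.

Let us say that $K$ is a \emph{set of uniqueness} if planar Brownian motion spends no time in $K$, and is the only Brownian motion off $K$ with this property.

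\begin{corollary}\label{cor1}
$K$ is a set of uniqueness if and only if $\gamma(K)=0$. Consequently:
\begin{enumerate}
\item[(a)] $K$ fails to be a set of uniqueness if and only if it carries a measure $\mu\ne0$ which gives mass at most $r$ to every disc of radius $r$ and satisfies $\iiint\varrho^{-2}\,d\mu\,d\mu\,d\mu<\infty$. Here $\varrho(x,y,z)$ is the radius of the circle through $x$, $y$, $z$.
\item[(b)] A set of finite length is a set of uniqueness if and only if it meets every rectifiable curve in a set of length zero.
\item[(c)] Finite unions and bi-Lipschitz images of sets of uniqueness are sets of uniqueness.
\end{enumerate}
\end{corollary}

Statements (a)--(c) are the known descriptions of the sets with $\gamma(K)=0$; see~\cite{To03, Da98, To05}, and~\cite{To14} for a complete account. For example, the four corner Cantor set with ratio $1/4$ has positive length and is hit by Brownian motion. Its analytic capacity is zero~\cite{Ga70}, so it cannot deflect a continuous path.

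The second result is quantitative.

\begin{theorem}\label{thm2}
Fix a starting point $z\in\Omega$.
\begin{enumerate}
\item[(a)] There is a constant $C=C(K,z)$ such that every Brownian motion off $K$ satisfies
\[
 |E(X_t)-z|\le\gamma(K)\bigl(\log(1+t)+C\bigr),\qquad t\ge0 .
\]
\item[(b)] For every $f\in\cB^\circ(K)$ there is a Feller diffusion $X^f$ which is a Brownian motion off $K$, spends no time in sets of area zero, and satisfies
\[
 E_z(X^f_t)=f'(\infty)\log t+O(1),\qquad t\to\infty .
\]
\end{enumerate}
In particular, formula~\eqref{formula} holds. It remains true if the supremum is restricted to Feller diffusions.
\end{theorem}

We turn to classification. Here we assume that $K$ is totally disconnected and has area zero, so that $\Omega$ is connected.

\begin{definition}
A diffusion which is a Brownian motion off $K$ is \emph{reflecting} if, for every starting point in $\Omega$, its paths are a.s.\ unbounded and spend no time in $K$. Two such diffusions are identified if their laws agree for all starting points in~$\Omega$.
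\end{definition}

The set $K$ belongs to the class $N_D$ of Ahlfors and Beurling~\cite{AB50} if every holomorphic function $F$ on $\Omega$ with $F'\in L^2(\Omega)$ is constant. It is \emph{uniformly disconnected}~\cite{DS97} if there is a constant $C$ such that, for all $r>0$, each component of the closed $r$-neighbourhood of $K$ has diameter at most $Cr$. The resolvent of a diffusion is denoted by $R_\lambda$.

\begin{theorem}[Feller's theorem for Cantor sets]\label{thm3}
Let $K$ be totally disconnected and of area zero.
\begin{enumerate}
\item[(a)] Every reflecting Brownian motion off $K$ has a $\sigma$-finite invariant measure on $\Omega$, unique up to a factor. Suitably normalized it equals $h\,dA$, where
\begin{equation}\label{Hf}
 H=h+i\tilde h=\frac{1+f}{1-f}
\end{equation}
for a unique $f\in\cB(K)$, called the \emph{symbol} of the process. If $u=R_\lambda g$ with $g\in C_c^\infty(\Omega)$, then for every piecewise smooth Jordan curve $\Gamma\subset\Omega$,
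\begin{equation}\label{wentzell}
 \oint_\Gamma\bigl(h\,\p_nu+\tilde h\,\p_\tau u\bigr)\,ds=\int_{\Omega\cap\Int\Gamma}h\,\Delta u\,dA .
\end{equation}
Here $n$ is the outer normal and $\tau$ the positively oriented tangent.
\item[(b)] For every $f\in\cB^\circ(K)$ the process $X^f$ is reflecting and has symbol $f$.
\item[(c)] If $K\in N_D$ and $f\in\cB^\circ(K)$, then $X^f$ is the only reflecting Brownian motion with symbol $f$. If $K\notin N_D$, this fails already for $f=0$.
\item[(d)] If $K$ is uniformly disconnected, then every reflecting Brownian motion off $K$ is determined by its symbol.
\end{enumerate}
\end{theorem}

\begin{remark}
Condition~\eqref{wentzell} says that no piece of $K$ absorbs flux, when flux is weighted with $H$. It is the counterpart of~\eqref{graph} with $a_v=c_v=0$, and $H$ takes the place of the weights $b_{v_l}$. As an example, let $K$ be the Cartesian square of the middle thirds Cantor set. It is uniformly disconnected, and $\gamma(K)>0$ because its dimension exceeds one. The symbol therefore maps its reflecting Brownian motions bijectively onto a set which lies between the infinite dimensional balls $\cB^\circ(K)$ and $\cB(K)$.
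\end{remark}

\section{Occupation Measures and Holomorphic Functions}\label{s:occ}

In this section $X$ is any Brownian motion off $K$, started at $z\in\C$. Let $\cT$ be the space of real functions in $C_c^\infty(\C)$ whose gradient vanishes near $K$. Continuity of the paths enters through the following lemma.

\begin{lemma}\label{l:test}
If $\chi\in C^\infty(\C)$ and $\nabla\chi=0$ near $K$, then \eqref{mart} is a local martingale. For $\chi\in\cT$ it is a martingale. Moreover, there is a constant $C=C(K)$ such that for every stopping time $T\le t$,
\begin{equation}\label{mom}
 E|X_T|^2\le C(1+|z|^2+t).
\end{equation}
\end{lemma}

\begin{proof}
There is $\delta>0$ such that on each disc of radius $\delta$ the function $\chi$ is either constant or equal to a function in $C_c^\infty(\Omega)$. Consider the successive times at which $X$ has moved a distance $\delta/4$. They tend to infinity by continuity. Between two of them $X$ stays in one disc from a fixed countable family, and this disc can be chosen at the earlier time. So \eqref{mart} is a martingale on each of these time intervals, and hence a local martingale. For $\chi\in\cT$ it is bounded on bounded time intervals.

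Now take $\chi\ge0$ equal to zero near $K$, and to $|\zeta|^2$ for large $|\zeta|$. Then $\Delta\chi$ is bounded, and \eqref{mom} follows by localization and Fatou's lemma.
\end{proof}

\begin{lemma}\label{l:period}
Let $w$ be a real distribution on $\Omega$ with $\langle w,\Delta\chi\rangle=0$ for all $\chi\in\cT$. Then $w=\Re F$ for a holomorphic function $F$ on $\Omega$.
\end{lemma}

\begin{proof}
Since $C_c^\infty(\Omega)\subset\cT$, Weyl's lemma shows that $w$ is harmonic. Let $\Gamma\subset\Omega$ be a smooth Jordan curve. Choose $\chi\in\cT$ equal to one inside $\Gamma$, and decreasing to zero across a thin collar of $\Gamma$ in $\Omega$. Green's formula on the collar gives $\oint_\Gamma\p_nw\,ds=0$. Such curves generate the first homology of $\Omega$. Hence $w$ has a single valued conjugate.
\end{proof}

For a finite measure $\mu$ of compact support put
\[
 U^\mu(\zeta)=\frac1\pi\int\log\frac1{|\zeta-\xi|}\,d\mu(\xi).
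\]
This function is lower semicontinuous, and $\frac12\Delta U^\mu=-\mu$.

Let $S\le T$ be bounded stopping times, and let $\Lambda\in\cF_S$. Assume that on $\Lambda$ the path $X([S,T])$ lies in a fixed bounded set, and $X_S$ lies in a fixed compact subset of $\Omega$. Define
\[
 \mu=P(X_S\in\cdot\,;\Lambda),\qquad\nu=P(X_T\in\cdot\,;\Lambda),\qquad
 m=E\Bigl(\int_S^T1_{\{X_s\in\,\cdot\,\cap\Omega\}}\,ds\,;\Lambda\Bigr),
\]
and set $M=\sup_K(U^\mu-U^\nu)$.

\begin{lemma}\label{l:key}
There is a holomorphic function $F$ on $\Omega$ with $F(\infty)=0$ such that
\begin{equation}\label{rep}
 m=\bigl(U^\mu-U^\nu+\Re F\bigr)\,dA\quad\text{on }\Omega,\qquad
 \pi F'(\infty)=\int\xi\,d(\nu-\mu)(\xi).
\end{equation}
Furthermore $0\le M<\infty$ and $|F'(\infty)|\le2M\gamma(K)$. If $\gamma(K)=0$, then $F=0$.
\end{lemma}

\begin{proof}
For $\chi\in\cT$, lemma~\ref{l:test} and optional stopping give
\[
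 \frac12\int\Delta\chi\,dm=\int\chi\,d(\nu-\mu)=\frac12\int(U^\mu-U^\nu)\,\Delta\chi\,dA .
\]
Lemma~\ref{l:period}, applied to $m-U^\mu+U^\nu$, yields the first formula in~\eqref{rep}. The measure $m$ has bounded support, and $\mu$ and $\nu$ have the same mass. So for large $|\zeta|$,
\[
 \Re F(\zeta)=U^\nu(\zeta)-U^\mu(\zeta)=\frac1\pi\Re\Bigl(\frac1\zeta\int\xi\,d(\nu-\mu)(\xi)\Bigr)+O(|\zeta|^{-2}).
\]
Hence $F$ is holomorphic at infinity. We may normalize $F(\infty)=0$, and the second formula follows.

Near $K$ the function $U^\mu$ is continuous. Thus $U^\mu-U^\nu$ is upper semicontinuous there, and $M<\infty$. Let $M<M''<M'$. In a neighbourhood of $K$ we have $U^\mu-U^\nu<M''$. Since $m\ge0$, it follows that $\Re F\ge-M''$ at the points of $\Omega$ in this neighbourhood. By the minimum principle, $\Re F>-M'$ on the unbounded component $\Omega_\infty$ of $\Omega$ and at infinity. In particular $M'>0$, which shows that $M\ge0$.

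The function $f=F/(F+2M')$ on $\Omega_\infty$, extended by zero to the other components, belongs to $\cB(K)$. As $f'(\infty)=F'(\infty)/(2M')$, we obtain $|F'(\infty)|\le2M'\gamma(K)$, and we let $M'\downarrow M$. If $\gamma(K)=0$, then $\Omega_\infty=\Omega$ and $f=0$, so that $F=0$.
\end{proof}

\section{Construction of the Processes $X^f$}\label{s:con}

We identify $\nabla u$ with the complex number $\p_xu+i\p_yu$, and a dot denotes the Euclidean scalar product. Let $H=h+i\tilde h$ be a Borel function on $\C$ with
\begin{equation}\label{ell}
 h\ge1/L,\qquad|H|\le L .
\end{equation}
Multiplication by $\overline H$ is a real $2\times2$ matrix with symmetric part $h\,\mathrm{Id}$. Therefore
\[
 \cE_H(u,\chi)=\frac12\int(\overline H\,\nabla u)\cdot\nabla\chi\,dA,\qquad u,\chi\in W^{1,2}(\C),
\]
is a uniformly elliptic form. Let $Z$ be the diffusion associated with it on $L^2(dA)$, and let $p_t$ be its transition density. Let $\sigma_t$ be the inverse of $t\mapsto\int_0^th(Z_s)\,ds$, so that $t/L\le\sigma_t\le Lt$. We set
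\[
 Y^H_t=Z_{\sigma_t}.
\]
This is a Feller diffusion; its basic properties are listed in appendix~\ref{a:div}.

Where $H$ is smooth, a direct computation gives
\begin{equation}\label{div}
 \frac1{2h}\Div(\overline H\,\nabla\chi)=\frac12\Delta\chi+\frac{\bar\p H}{h}\cdot\nabla\chi .
\end{equation}
Suppose that $H$ is holomorphic on $\Omega$. Then the last term vanishes there, and lemma~\ref{l:Y} shows that $\chi=R_1(\chi-\frac12\Delta\chi)$ for all $\chi\in C_c^\infty(\Omega)$. Hence \emph{$Y^H$ is a Brownian motion off $K$}.

\begin{lemma}\label{l:drift}
Assume that $H$ satisfies~\eqref{ell}, is holomorphic on $\{|\zeta|>R\}$, and has the expansion $H(\zeta)=1+c/\zeta+O(|\zeta|^{-2})$. Then
\[
 \Bigl|E_z(Y^H_t)-\frac c2\log t\Bigr|\le C,\qquad t\ge1,
\]
where $C$ depends only on $L$, $R$ and $z$.
\end{lemma}

\begin{proof}
Write $Y=Y^H$. It is a Brownian motion off the closed disc of radius $R$. Choose two smooth radial functions $\eta$ and $q$ which vanish near this disc, with $\Delta q\ge0$, such that $\eta=1$ and $q=\log|\zeta|+\text{const}$ for large $|\zeta|$. Put
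\[
 \phi(\zeta)=\eta(\zeta)\zeta-c\,q(\zeta),\qquad k=h\,\Delta\phi .
\]
Then $k$ has compact support. On large circles $h=1+r^{-1}\Re(ce^{-i\theta})+O(r^{-2})$, and Green's formula gives
\[
 \int k\,dA=\lim_{r\to\infty}\int_0^{2\pi}(h\,\p_r\phi-\phi\,\p_rh)\,r\,d\theta=\pi c+\pi c-2\pi c=0 .
\]
By lemma~\ref{l:test}, where \eqref{mom} provides uniform integrability,
\[
 E_z\phi(Y_t)-\phi(z)=\frac12E_z\int_0^{\sigma_t}k(Z_s)\,ds .
\]
Since $k$ has integral zero, \eqref{nash} implies $|E_zk(Z_s)|\le C\min(1,s^{-1-\alpha})$. So the integral over $[0,t/L]$ contributes a bounded amount. By~\eqref{gauss} the rest is at most
\[
 \int_{t/L}^{Lt}E_z|k(Z_s)|\,ds\le C\int_{t/L}^{Lt}\frac{ds}s\le C .
\]
Therefore $E_z(Y_t)=c\,E_zq(Y_t)+O(1)$.

It remains to show that $E_zq(Y_t)=\frac12\log t+O(1)$. The upper bound follows from \eqref{mom} and Jensen's inequality. For the lower bound we use $\Delta q\ge0$:
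\[
 E_zq(Y_t)-q(z)\ge\frac12E_z\int_0^{t/L}(h\,\Delta q)(Z_s)\,ds=E_zq(Z_{t/L})-q(z).
\]
By~\eqref{gauss} we have $P_z(|Z_s|\le r)\le Cr^2/s$, and hence $E_z\log|Z_s|\ge\frac12\log s-C$. As $q\ge\log|\zeta|-C$, the proof is complete.
\end{proof}

For $f\in\cB^\circ(K)$ we set $f=0$ on $K$ and define $H$ by~\eqref{Hf}. Then \eqref{ell} holds for some $L$, and we put $X^f=Y^H$.

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}\label{s:p12}

\begin{proof}[Proof of theorem~\ref{thm2}]
Let $\tau_n$ be the exit time from the disc of radius $n>|z|$. Apply lemma~\ref{l:key} with $S=0$, $T=t\wedge\tau_n$, and $\Lambda$ the whole space. It gives
\[
 |E(X_T)-z|\le2\gamma(K)\,\sup_{\zeta\in K}E\log\frac{|X_T-\zeta|}{|z-\zeta|}.
\]
By Jensen's inequality and~\eqref{mom}, the supremum is at most $\frac12\log(1+t)+C(K,z)$. Also by~\eqref{mom}, $E(X_T)\to E(X_t)$ as $n\to\infty$. This proves~(a).

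Statement~(b) follows from lemmas~\ref{l:Y} and~\ref{l:drift}, because \eqref{Hf} gives $c=2f'(\infty)$. The supremum of $|f'(\infty)|$ over $\cB^\circ(K)$ equals $\gamma(K)$, so (a) and (b) imply~\eqref{formula}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm1}]
``(a)$\Rightarrow$(b)'' For $\chi\in C_c^\infty(\C)$ put
\[
 N_t=\chi(X_t)-\frac12\int_0^t(1_\Omega\,\Delta\chi)(X_s)\,ds .
\]
Since $\gamma(K)=0$, we have $F=0$ in lemma~\ref{l:key}. Since $K$ has area zero, the identity $m=(U^\mu-U^\nu)\,dA$ holds on the whole plane. Integrating $\frac12\Delta\chi$ against it, we find
\begin{equation}\label{dyn}
 E(N_T-N_S;\Lambda)=0
\end{equation}
for all $S$, $T$, $\Lambda$ as in that lemma.

Now let $s<t$ and $\Lambda_0\in\cF_s$. With $\tau_n$ as above, set
\[
 T=t\wedge\tau_n,\qquad S_\epsilon=\inf\{r\ge s,\ \dist(X_r,K)\ge\epsilon\}.
\]
Equation~\eqref{dyn}, with $S=S_\epsilon\wedge T$ and $\Lambda=\Lambda_0\cap\{S_\epsilon<T\}$, gives
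\[
 E(N_T-N_{S_\epsilon\wedge T};\Lambda_0)=0 .
\]
As $\epsilon\downarrow0$, the time $S_\epsilon$ decreases to $S_0=\inf\{r\ge s,\ X_r\in\Omega\}$. On $[s,S_0)$ the path lies in the totally disconnected set $K$. So $X$ and $N$ are constant there. Letting $\epsilon\downarrow0$ and then $n\to\infty$, we obtain $E(N_t-N_s;\Lambda_0)=0$. Thus $N$ is a martingale.

Taking $\chi$ locally equal to the coordinates and to their products, we see that $X$ is a local martingale with the brackets required in definition~\ref{def1}. These brackets are bounded by $t$, so $X$ is a martingale.

\smallskip
``(b)$\Rightarrow$(c)'' This is immediate.

\smallskip
``(c)$\Rightarrow$(a)'' If $\gamma(K)>0$, there is $f\in\cB^\circ(K)$ with $f'(\infty)\ne0$. By theorem~\ref{thm2}, $X^f$ is not a martingale.

\smallskip
``(b)$\Rightarrow$(d)'' By It\^o's formula $X$ is a Brownian motion off $K$. So $\ell=X-W$ is a continuous non-decreasing martingale, and it vanishes.

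\smallskip
``(d)$\Rightarrow$(a)'' Suppose that $\gamma(K)>0$. We use Tolsa's theorem~\cite{To03} that $\gamma$ is comparable to $\gamma_+$. It provides a positive measure $\mu\ne0$ on $K$ whose Cauchy transform $\mathcal C\mu(\zeta)=\int(\zeta-\xi)^{-1}d\mu(\xi)$ satisfies $|\mathcal C\mu|\le1$ almost everywhere. Let $\rho_n\ge0$ be a radial mollifier supported in the disc of radius $1/n$, and put
\[
 H_n=1+\tfrac12\,\mathcal C\mu*\rho_n .
\]
These functions are smooth and satisfy~\eqref{ell} with $L=2$. The derivative $\bar\p H_n=\frac\pi2\,\mu*\rho_n$ is real, non-negative, and supported within distance $1/n$ of $K$.

Start $Y^{H_n}$ at a fixed point $z$. By~\eqref{div} we have $Y^{H_n}=W^n+\ell^n$, where $W^n$ is a Brownian motion. The process $\ell^n$ is real and non-decreasing, and it grows only within distance $1/n$ of $K$. The pairs $(Y^{H_n},W^n)$ are tight by lemma~\ref{l:Y}. Any limit $(X,W)$, with $\ell=X-W$, has the form described in~(d).

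Lemma~\ref{l:drift} applies uniformly in $n$, with $c=\mu(K)/2$. By~\eqref{mom} the expectations converge along the subsequence. Hence $E(\ell_t)=\frac14\mu(K)\log t+O(1)$, and $\ell\ne0$.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor1}]
Let $\gamma(K)=0$. Then $K$ has area zero, and a delayed Brownian motion with $I_t=t$ is a Brownian motion by L\'evy's theorem. Let $\gamma(K)>0$. If $K$ has positive area, planar Brownian motion spends time in $K$. If $K$ has area zero, then $X^f$ with $f'(\infty)\ne0$ spends no time in $K$ and is not a Brownian motion.
\end{proof}

\section{Proof of Theorem~\ref{thm3}}\label{s:p3}

Now $K$ is totally disconnected and has area zero. Statement~(a) is contained in the next two lemmas, in which $X$ is a reflecting Brownian motion off $K$.

\begin{lemma}\label{l:inv}
Up to a factor, $X$ has exactly one $\sigma$-finite invariant measure on $\Omega$. It is a multiple of $h\,dA$, with $h$ given by~\eqref{Hf} for a unique $f\in\cB(K)$.
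\end{lemma}

\begin{proof}
We use the cycle construction of Khas'minskii~\cite{Kh60}. Let $K$ lie in the open disc of radius $R$ about the origin, and let $C_1$, $C_2$ be the circles of radii $R$, $2R$. Let $T$ be the first hitting time of $C_1$ after the first hitting time of $C_2$. The paths are unbounded and planar Brownian motion is recurrent, so $T<\infty$ a.s.

The last part of each cycle is a Brownian path from $C_2$ to $C_1$. Hence the positions at the ends of successive cycles form a Doeblin chain on $C_1$, with an invariant law $\rho$. For the same reason $X$ spends infinite time in every set of positive area outside $C_1$, that is, it is Harris recurrent. The measure
\[
 m=E_\rho\int_0^T1_{\{X_t\in\,\cdot\,\}}\,dt
\]
is invariant and is carried by $\Omega$. Uniqueness follows from Harris recurrence~\cite{AKR67}.

Let $Q\subset\Omega$ be compact. Since $\Omega$ is connected, a Brownian motion started in $Q$ has a probability bounded away from zero of hitting first $C_2$ and then $C_1$, within unit time and before it hits $K$. Therefore $m(Q)<\infty$.

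For $\chi\in\cT$, optional stopping at $T$ now gives $\int\Delta\chi\,dm=0$. By lemma~\ref{l:period}, $m=\Re H\,dA$ with $H$ holomorphic, and $\Re H>0$ by the minimum principle. Such a function extends holomorphically to infinity, with $\Re H(\infty)>0$. After multiplying by a positive constant and adding an imaginary one, we have $H(\infty)=1$. This determines $H$, and $f=(H-1)/(H+1)$ belongs to $\cB(K)$.
\end{proof}

From now on $m=h\,dA$. For $\chi\in\cT$ and $u\in C^\infty(\Omega)$ the expression $\cE_H(u,\chi)$ makes sense even if $H$ is unbounded, because $\nabla\chi$ has compact support in $\Omega$.

\begin{lemma}\label{l:weak}
Let $g\in C_c^\infty(\Omega)$, $\lambda>0$ and $u=R_\lambda g$. Then $u$ is bounded, it is smooth on $\Omega$, and $\lambda u-\frac12\Delta u=g$ there. Moreover $u\in L^1(m)$, $\nabla u\in L^2(m)$, and
\begin{equation}\label{weak}
 \cE_H(u,\chi)+\int(\lambda u-g)\,\chi\,dm=0,\qquad\chi\in\cT .
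\end{equation}
In particular, \eqref{wentzell} holds.
\end{lemma}

\begin{proof}
The first statements follow from the strong Markov property at the exit times of discs in $\Omega$. Since $m$ is invariant, $u$ belongs to $L^1(m)\cap L^2(m)$. The martingale
\[
 N_t=u(X_t)-u(X_0)-\int_0^t(\lambda u-g)(X_s)\,ds
\]
therefore satisfies $E_m(N_1^2)<\infty$. Its quadratic variation is at least $\int_0^t(1_\Omega|\nabla u|^2)(X_s)\,ds$, so $\nabla u\in L^2(m)$.

For $\chi\in\cT$ put
\[
 k=(\lambda u-g)\chi+\tfrac12u\,\Delta\chi+\nabla u\cdot\nabla\chi,
\]
where the last two terms are zero near $K$. This function is bounded and $m$-integrable. The process $(u\chi)(X_t)-\int_0^tk(X_s)\,ds$ is a martingale. To see this, argue as in lemma~\ref{l:test}: use $N$ on discs where $\chi$ is constant, and It\^o's formula on discs in $\Omega$. Invariance of $m$ now gives $\int k\,dm=0$.

Integration by parts and the Cauchy--Riemann equations yield
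\begin{align*}
 \int h\,u\,\Delta\chi\,dA&=-\int h\,\nabla u\cdot\nabla\chi\,dA-\int u\,\nabla h\cdot\nabla\chi\,dA,\\
 -\int u\,\nabla h\cdot\nabla\chi\,dA&=\int\tilde h\,(\p_yu\,\p_x\chi-\p_xu\,\p_y\chi)\,dA .
\end{align*}
With these identities, $\int k\,dm=0$ becomes~\eqref{weak}. Finally let $\chi$ equal one inside $\Gamma$ and decrease to zero across a collar of $\Gamma$. As the collar shrinks, \eqref{weak} turns into~\eqref{wentzell}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm3}]
Statement~(a) has just been proved, and (b) follows from lemmas~\ref{l:Y} and~\ref{l:inv}.

For the uniqueness statements, note that $R_\lambda(z,\cdot)$ is carried by $\Omega$ when $z\in\Omega$. Hence the functions $R_\lambda g$ on $\Omega$, with $g\in C_c^\infty(\Omega)$ and $\lambda>0$, determine the Laplace transforms of all finite dimensional distributions. So they determine the process.

\smallskip
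\emph{Statement (c).} Let $K\in N_D$, and let $X$ have symbol $f\in\cB^\circ(K)$. Then $H$ satisfies~\eqref{ell}. By lemmas~\ref{l:weak} and~\ref{l:ND}, $u=R_\lambda g$ belongs to $W^{1,2}(\C)$, and \eqref{weak} extends to all $\chi\in W^{1,2}(\C)$. By lemma~\ref{l:Y}, $u$ agrees on $\Omega$ with the corresponding function for $X^f$. Hence $X=X^f$.

Let $K\notin N_D$. By lemma~\ref{l:ND}, the closure $\mathcal D$ of $\cT$ in $W^{1,2}(\C)$ is a proper subspace. Such subspaces were studied in dimension one in~\cite{FFY05}. The algebra $\cT$ is stable under composition with smooth functions vanishing at zero. It separates points, because $K$ is totally disconnected. Therefore $\frac12\int|\nabla u|^2dA$, with domain $\mathcal D$, is a regular, strongly local Dirichlet form on $L^2(dA)$. It is recurrent, since $\cT$ contains the usual logarithmic cut-off functions.

By~\cite[Theorems~7.2.1 and~4.5.3]{FOT11} this form defines a conservative diffusion outside a properly exceptional set. Its generator acts as $\frac12\Delta$ on $C_c^\infty(\Omega)$, so it is a Brownian motion off $K$. As $\Omega$ is connected and has full measure, it is irreducible. From quasi every point its paths are unbounded~\cite[Theorem~4.7.1]{FOT11} and spend no time in $K$.

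The exceptional set is polar for planar Brownian motion, because $\mathcal D\subset W^{1,2}(\C)$ with the same norm. From an exceptional point of $\Omega$ we let the process run as a Brownian motion until it leaves a small disc in $\Omega$, and then continue it. The exceptional points of $K$ are made into traps. The result is a reflecting Brownian motion with invariant measure $dA$, hence with symbol $0$. It differs from the planar Brownian motion $X^0$, since $\mathcal D\ne W^{1,2}(\C)$.

\smallskip
\emph{Statement (d).} Consider two reflecting Brownian motions with the same symbol, and let $w$ be the difference of the two functions $R_\lambda g$. By lemma~\ref{l:weak}, $w$ is bounded, $\Delta w=2\lambda w$ on $\Omega$, $w\in L^1(m)$, $\nabla w\in L^2(m)$, and $w$ satisfies~\eqref{wentzell}. We show that $w=0$. Constants $C$ below do not depend on $r$ or $j$.

Tile the plane by regular hexagons of diameter $r$, and remove the closed hexagons which meet the closed $r$-neighbourhood of $K$. Let $\Omega_r$ be the unbounded component of what remains. It is bounded by finitely many disjoint Jordan polygons $\Gamma_j$ with disjoint interiors, at distance at least $r$ from $K$. By uniform disconnectedness each $\Gamma_j$ has length at most $Cr$. Let $V_j\subset\Omega$ be the $r/2$-neighbourhood of $\Gamma_j$. The sets $V_j$ have bounded overlap. Both $V_j$ and the interior of $\Gamma_j$ lie within distance $Cr$ of $K$.

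Put $J=h\,\p_nw+\tilde h\,\p_\tau w$ on $\Gamma_j$. By~\eqref{div} and the divergence theorem,
\begin{equation}\label{green}
 \int_{\Omega_r}\bigl(|\nabla w|^2+2\lambda w^2\bigr)\,dm=-\sum_j\oint_{\Gamma_j}w\,J\,ds .
\end{equation}
There is no contribution from infinity, because there $H$ is bounded and $w$, $\nabla w$ are square integrable.

Fix $\zeta_j\in\Gamma_j$ and write $w=w(\zeta_j)+(w-w(\zeta_j))$. By~\eqref{wentzell}, the constant parts contribute at most
\[
 2\lambda\,\sup|w|\int_{\{\dist(\cdot,K)\le Cr\}}|w|\,dm
\]
to the sum in~\eqref{green}. This tends to zero with $r$.

For the other parts, observe that $\oint_{\Gamma_j}(w-w(\zeta_j))\,\p_\tau w\,ds=0$. So we may replace $\tilde h$ by $\tilde h-\tilde h(\zeta_j)$ in $J$. By Harnack's inequality $h$ is comparable to $h(\zeta_j)$ on $V_j$. On $\Gamma_j$ we have $|\nabla\tilde h|=|\nabla h|\le Ch/r$, and hence $|\tilde h-\tilde h(\zeta_j)|\le Ch(\zeta_j)$. Furthermore $|\nabla w|^2$ is subharmonic on $\Omega$. It follows that
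\[
 \Bigl|\oint_{\Gamma_j}\bigl(w-w(\zeta_j)\bigr)J\,ds\Bigr|
 \le Cr^2h(\zeta_j)\sup_{\Gamma_j}|\nabla w|^2\le C\int_{V_j}|\nabla w|^2\,dm .
\]
The sum over $j$ tends to zero with $r$, since $\nabla w\in L^2(m)$. Every point of $\Omega$ belongs to $\Omega_r$ for all small $r$. Thus \eqref{green} implies $w=0$.
\end{proof}

\section{Discussion of Higher Dimensions}\label{s:dim}

The usual substitute for $\gamma$ in $\R^d$ is the Lipschitz harmonic capacity, which vanishes on sets of zero $(d-1)$-dimensional Hausdorff measure. It does not govern Feller's problem for $d\ge3$.

Let $K\subset\C$ be the middle thirds Cantor set. It is not polar, so a planar Brownian motion $W$ has a non-zero positive continuous additive functional $\ell$ carried by $K$. Let $\beta$ be an independent linear Brownian motion. Then $(W,\beta+\ell)$ is a diffusion in $\R^3$ which moves as a Brownian motion outside $K\times\R$ and spends no time in this set. It is not a martingale, although $K\times\R$ has dimension less than two.

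In this example the particle slides along the singular set. In the plane, a set which allows such sliding contains a continuum, and so its analytic capacity is already positive.

\appendix

\section{Diffusions in Divergence Form}\label{a:div}

Assume~\eqref{ell}. We quote the theorems of Nash~\cite{Na58} and Aronson~\cite{Ar68}; for non-symmetric coefficients see also~\cite{Os87}. The semigroup of $\cE_H$ on $L^2(dA)$ has a continuous kernel $p_t(z,\zeta)\ge0$, with integral one in each variable. There are constants $C,\alpha>0$, depending only on $L$, such that
\begin{align}
 p_t(z,\zeta)&\le Ct^{-1}\exp\bigl(-|z-\zeta|^2/(Ct)\bigr),\label{gauss}\\
 |p_t(z,\zeta)-p_t(z,\zeta')|&\le Ct^{-1-\alpha}|\zeta-\zeta'|^{2\alpha},\label{nash}
\end{align}
and \eqref{nash} holds in the first variable as well. The kernel is the transition density of a Feller diffusion $Z$.

\begin{lemma}\label{l:Y}
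$Y^H$ is a Feller diffusion with invariant measure $h\,dA$. Its paths are a.s.\ unbounded, and it spends no time in any given set of area zero. For fixed $L$ and a fixed starting point, the laws of the processes $Y^H$ are tight. If $g$ is bounded and has compact support, then $u=R_\lambda g$ is continuous, and it is the unique solution in $W^{1,2}(\C)$ of
\[
 \cE_H(u,\chi)+\int(\lambda u-g)\,\chi\,h\,dA=0,\qquad\chi\in W^{1,2}(\C).
\]
\end{lemma}

\begin{proof}
As a time change of $Z$, the process $Y^H$ is a diffusion. Since $\sigma$ is $L$-bi-Lipschitz, the statements about paths and tightness follow from~\eqref{gauss} and Kolmogorov's criterion.

Let $G_\lambda$ be the resolvent of $Z$. We have
\[
 u(z)=E_z\int_0^\infty\exp\Bigl(-\lambda\int_0^th(Z_s)\,ds\Bigr)(hg)(Z_t)\,dt .
\]
Hence $|u|\le L\,G_{\lambda/L}|g|$, so $u$ is bounded, integrable and vanishes at infinity. The Feynman--Kac identity gives $u=G_1(hg+u-\lambda hu)$. Consequently $u$ is continuous, belongs to $W^{1,2}(\C)$, and solves the equation. The solution is unique by coercivity.

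Integrating the Feynman--Kac identity, we obtain $\lambda\int hu\,dA=\int hg\,dA$, which is the invariance of $h\,dA$. Finally $R_\lambda$ preserves $C_0(\C)$ and the paths are continuous. So $Y^H$ is a Feller process by~\cite[Theorem~B.3]{KPS12}.
\end{proof}

\section{The Class $N_D$}\label{a:ND}

The next lemma is known; see~\cite{AB50, He74}. We include a proof in the form in which we use it.

\begin{lemma}\label{l:ND}
Let $K$ be totally disconnected and of area zero. Then $K\in N_D$ if and only if $\cT$ is dense in $W^{1,2}(\C)$. In that case every $u\in C^\infty(\Omega)$ with $u,\nabla u\in L^2(\Omega)$ belongs to $W^{1,2}(\C)$.
\end{lemma}

\begin{proof}
Let $K\in N_D$, and let $u$ be as stated. Subtract from $\nabla u$ its projection in $L^2(\Omega)$ onto the closure of $\{\nabla\chi,\ \chi\in\cT\}$. The remainder is the gradient of a function $w$ on $\Omega$, and $\int w\,\Delta\chi\,dA=0$ for all $\chi\in\cT$. By lemma~\ref{l:period}, $w=\Re F$ with $F'\in L^2(\Omega)$. Hence $w$ is constant.

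Thus $\nabla\chi_n\to\nabla u$ in $L^2(\C)$ for some $\chi_n\in\cT$. By Poincar\'e's inequality there are constants $c_n$ such that $\chi_n-c_n$ converges in $W^{1,2}_{\mathrm{loc}}(\C)$. Since $\Omega$ is connected and has full measure, we may arrange that the limit is $u$. So $u\in W^{1,2}(\C)$. If $u\in C_c^\infty(\C)$, multiply $\chi_n-c_n$ by a cut-off function which equals one near $K$ and on the support of $u$. This shows that $\cT$ is dense.

Conversely, let $\cT$ be dense, and let $F$ be holomorphic on $\Omega$ with $F'\in L^2(\Omega)$. For $\chi\in\cT$, two integrations by parts give
\[
 \int F'\,\bar\p\chi\,dA=\int_\Omega\bar\p F\,\p\chi\,dA=0 .
\]
By density this holds for all $\chi\in C_c^\infty(\C)$. So $F'$ is an entire function in $L^2(\C)$, and it vanishes.
\end{proof}

\end{document}
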